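\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cone}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Skein relations and the uniqueness of almost all Markov numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Markov numbers are the values of the cluster variables of the once-punctured torus when the initial variables are set to $1$. The uniqueness conjecture of Frobenius asserts that each of them is the largest entry of only one Markov triple. We prove the conjecture for almost all Markov numbers: the number of Markov numbers up to $x$ is asymptotic to a constant times $(\log x)^2$, and at most $O((\log x)^{1+\eps})$ of them are exceptions. More generally, on every hyperbolic one-holed or once-punctured torus, all but $O(L^{1+\eps})$ of the simple closed geodesics of length at most $L$ are determined by their length, up to isometries of the torus. The proof combines a formula for lengths, derived from the skein relations, with a count of lattice points.
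\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the cluster algebra of a marked surface \cite{FST}, arcs and loops give rise to Laurent polynomials. These can be computed from perfect matchings of snake and band graphs \cite{MSW}, or from products of $2\times2$ matrices, and Musiker and Williams \cite{MW} used the matrices to show that they satisfy skein relations. Once such formulas are available, one can ask whether the numbers they produce distinguish the curves.

For the once-punctured torus this question is much older than cluster algebras. A \emph{Markov triple} is a solution in positive integers of
\[
m_1^2+m_2^2+m_3^2=3m_1m_2m_3,
\]
considered up to order, and its entries are the \emph{Markov numbers} $1,2,5,13,29,34,\dots$. They count the perfect matchings of the snake graphs of arcs on the torus \cite{Pro}, and they are one third of the traces of the simple loops on the modular torus \cite{Cohn}. The \emph{uniqueness conjecture}, which goes back to Frobenius \cite{Fro} in 1913, says that a Markov triple is determined by its largest entry $m$; see \cite{Aig} for its history. It is known under conditions on the factorization of $m$ or $3m\pm2$, for instance when $m$ is a prime power \cite{Bar,But,Sch1}. However, almost all Markov numbers are composite \cite{BGS}. Another line of work compares Markov numbers along lines in the lattice of slopes \cite{RS,LLRS,McS,Gas}. To our knowledge, the conjecture was not known for a positive proportion of the Markov numbers.

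In this paper we prove that the number of Markov numbers $m\le x$ for which the conjecture fails is
\[
O_\eps\big((\log x)^{1+\eps}\big)\qquad\text{for every }\eps>0 .
\]
This is roughly the square root of the number of Markov numbers up to $x$. It follows that Zagier's asymptotic formula \cite{Zag}, which counts triples, also counts the Markov numbers themselves. The proof does not use the integrality of traces, and it applies to every hyperbolic torus with one cusp or one boundary component. We do not prove the full conjecture: our method bounds the number of exceptions but does not rule out any particular one.

The argument starts from the norm of McShane and Rivin \cite{MR}, whose values on primitive vectors of $\Z^2$ give the lengths of the simple closed geodesics. The skein relations show that its curvature is concentrated in corners whose sizes decay exponentially. Thus it is piecewise linear, with few pieces, up to a very small error. As in the determinant method \cite{BP}, pairs of vectors of equal norm are then confined to a small number of rational subspaces of $\R^4$. The main work is to show that such a subspace contains few pairs unless it comes from an isometry. We do this by comparing the corners of the two norms.

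The corners of the norm were studied by McShane and Rivin and computed for the modular torus by Gaster \cite{Gas}. In the cusped case our Proposition \ref{prop:formula} is essentially an identity of Hines \cite{Hin}. Doan, Li and Nguyen \cite{DLN} used the flatness of the norm to bound the multiplicity of a single length $L$ by $O((\log L)^2)$, and Lemma \ref{lem:mult} is a form of their bound. We include proofs of both statements. The new part of the paper is the count of all coincidences, in Sections \ref{sec:plane} and \ref{sec:hyperplane}.

Section \ref{sec:traces} contains background and the precise statements of our results. In Section \ref{sec:formula} we derive the formula for lengths, and in Section \ref{sec:cones} we record its first consequences. We count the coincidences lying in a plane in Section \ref{sec:plane}. Finally, in Section \ref{sec:hyperplane} we treat hyperplanes and complete the proof.

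\section{Traces of simple loops on the torus}\label{sec:traces}

\subsection{Skein relations}
Fix $b\ge0$, and put $\kappa=\cosh^2(b/4)$. By a \emph{torus} we mean a hyperbolic surface $X$ of genus one with one geodesic boundary component of length $b$ (one cusp if $b=0$), together with an identification $H_1(X,\Z)=\Z^2$. The nonperipheral simple closed geodesics of $X$ correspond to the pairs $\pm v$ of primitive vectors. We let $N(v)$ be half the length of this geodesic, and set $t(v)=2\cosh N(v)$.

For every basis $(u,v)$ of $\Z^2$ we have
\begin{gather}
t(u+v)+t(u-v)=t(u)\,t(v),\label{eq:skein}\\
t(u)^2+t(v)^2+t(u+v)^2-t(u)\,t(v)\,t(u+v)=4-4\kappa; \label{eq:fricke}
\end{gather}
see \cite{Gol}. When $b=0$, the number $t(v)$ is the value of the Laurent polynomial which \cite{MW} attaches to the loop, taken at the lambda lengths of $X$ with all coefficient variables equal to $1$. Equation \eqref{eq:skein} is then the skein relation for two loops that cross once.

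By \eqref{eq:skein}, the three values $t(u)$, $t(v)$, $t(u+v)$ determine the function $t$. This function in turn determines the torus: if $X_1,X_2$ have trace functions $t_1,t_2$, and $t_1=t_2\circ M$ with $M\in GL_2(\Z)$, then $M$ is induced by an isometry $X_1\to X_2$. Isometries are allowed to reverse orientation.

\subsection{Markov numbers}
The \emph{modular torus} is the cusped torus with $t(1,0)=t(0,1)=t(1,1)=3$. By Markov's theorem, the Markov triples are exactly the triples $\frac13(t(u),t(v),t(u+v))$, where $(u,v)$ runs over the bases of $\Z^2$ \cite{Cohn,Aig}. The following is standard.

\begin{lemma}\label{lem:markov}
If $m$ is the largest entry of $k$ different Markov triples, then the modular torus has $k$ simple closed geodesics of trace $3m$, no two of which are related by an isometry.
\end{lemma}

\begin{proof}
Write such a triple as $\frac13(t(u),t(v),t(s))$, with $s=u+v$ and $t(s)=3m$. It suffices to see that $s$ determines the triple. Put $t_j=t(u+js)$. The ways of writing $s$ as the sum of a basis correspond to the pairs $(t_j,t_{j-1})$. We have $t_0,t_{-1}\le t(s)$, and all traces are at least $3$. The recurrence $t_{j+1}+t_{j-1}=t(s)t_j$ then shows that every other $t_j$ exceeds $t(s)$.
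\end{proof}

\subsection{Statement of the results}

\begin{definition}[\emph{Coincidences}]
Let $X_1,X_2$ be tori with the same $b$, possibly equal to each other. A \emph{coincidence} is a pair $(v_1,v_2)$ of primitive vectors with $N_1(v_1)=N_2(v_2)$, and this common value is its \emph{size}. It is \emph{trivial} if some isometry $X_1\to X_2$ carries the first geodesic to the second.
\end{definition}

\begin{theorem}\label{thm:main}
For every $\eps>0$, the number of nontrivial coincidences of size at most $L$ is $O(L^{1+\eps})$. The implied constant depends only on $X_1$, $X_2$ and $\eps$.
\end{theorem}

\begin{corollary}\label{cor:markov}
The number of Markov numbers $m\le x$ which are the largest entry of more than one Markov triple is $O_\eps((\log x)^{1+\eps})$. The number of all Markov numbers $m\le x$ is
\[
c_0(\log x)^2+O_\eps\big((\log x)^{1+\eps}\big),\qquad c_0=0.1807\ldots .
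\]
\end{corollary}

\begin{proof}
Zagier \cite{Zag} proved that the number of Markov triples with largest entry at most $x$ is $c_0(\log x)^2+O(\log x\,(\log\log x)^2)$. Every Markov number is the largest entry of some triple. By Lemma \ref{lem:markov}, one which is the largest entry of $k$ triples gives at least $k-1$ nontrivial coincidences, of size at most $\log 3x$. Both statements now follow from Theorem \ref{thm:main}.
\end{proof}

On any torus, the number of simple closed geodesics of length at most $L$ is asymptotic to a positive constant times $L^2$ \cite{MR}. The next statement is immediate from Theorem \ref{thm:main}.

\begin{corollary}\label{cor:tori}
On any torus, all but $O(L^{1+\eps})$ of the simple closed geodesics of length at most $L$ share their length with no simple closed geodesics other than their images under isometries. Two nonisometric tori with the same $b$ have only $O(L^{1+\eps})$ simple lengths up to $L$ in common.
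\end{corollary}

Schmutz Schaller \cite{Sch2} conjectured that simple lengths on a once-punctured torus have multiplicity at most $6$. Finite subgroups of $PGL_2(\Z)$ have order at most $6$, so Corollary \ref{cor:tori} proves this for almost all lengths, on every torus. Note that the exceptional set cannot be removed from Corollary \ref{cor:tori}, since tori with nontrivial coincidences are dense in Teichm\"uller space \cite{MP}.

\section{A formula for the length of a simple loop}\label{sec:formula}

\begin{definition}[\emph{Farey cones}]
For a basis $(u,v)$ of $\Z^2$, the open cone $C=\cone uv=\{pu+qv: p,q>0\}$ is a \emph{Farey cone}. Its \emph{endpoints} are $u$ and $v$, its \emph{mediant} is $s=u+v$, and its \emph{children} are $\cone us$ and $\cone sv$. Its \emph{descendants} are $C$, its children, their children, and so on. We put $h(C)=\min(N(u),N(v))$.
\end{definition}

Every primitive vector in $C$ is the mediant of exactly one descendant of $C$. For a primitive vector $r$, define its \emph{weight} by
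\[
w(r)=W(N(r)),\qquad W(y)=\tfrac12\log\Big(1+\frac{\kappa}{\sinh^2y}\Big).
\]
For $y$ bounded away from $0$ we have $W(y)\asymp e^{-2y}$, and
\begin{equation}\label{eq:W}
W(y)=2\kappa e^{-2y}\big(1+O(e^{-2y})\big),\qquad W'(y)=O(e^{-2y}).
\end{equation}

\begin{prop}\label{prop:formula}
The function $N$ extends to a norm on $\R^2$, and for all $x\in\R^2$,
\begin{equation}\label{eq:formula}
N(x)=\sum_{\pm r}w(r)\,|\det(r,x)|,
\end{equation}
where the sum is over primitive vectors up to sign.
\end{prop}

\begin{proof}
Let $(u,v)$ be a basis. Solving the recurrence \eqref{eq:skein} and substituting in \eqref{eq:fricke}, we find $A_\pm>0$ with
\begin{equation}\label{eq:twist}
t(v+ju)=A_+e^{jN(u)}+A_-e^{-jN(u)},\qquad A_+A_-=e^{2w(u)}>1 .
\end{equation}
Because $A_+A_->1$, each of the two terms is less than $e^{N(v+ju)}$. Hence $N(v+ju)+N(-v+ku)>(j+k)N(u)$ for all $j,k$. So if we cut the plane into finitely many Farey cones and interpolate $N$ linearly on each, the result is convex. Any finite set of primitive vectors can be included among the endpoints. Therefore $N$ extends to a seminorm on $\R^2$.

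By \eqref{eq:twist}, the one-sided derivatives of $N$ at $u$ in the directions $\pm v$ are $\log A_\pm$, and their sum is $2w(u)>0$. Thus $N$ has a corner in every rational direction. A seminorm on the plane with a nonzero kernel is the absolute value of a linear form, so $N$ is a norm.

Like every norm on the plane, $N$ can be written as $\int|\det(e,x)|\,d\mu(e)$, with $\mu$ a finite positive measure on the Euclidean unit vectors modulo sign. The computation of the corners shows that the rational directions contribute the right side of \eqref{eq:formula}. It remains to show that the irrational directions have measure zero.

For large $R$, the $O(R^2)$ primitive vectors of norm at most $R$ cut the plane into cones. If $u,v$ are consecutive, then the triangle $0,u,v$ contains no other lattice point. So $C=\cone uv$ is a Farey cone, and $N(u+v)>R$. We call these the \emph{cones of level $R$}. Their angles tend to $0$ as $R\to\infty$, so that $N(u-v)\le\max(N(u),N(v))\le R$ for large $R$. Thus $t(v+u)>t(v-u)$, which gives $A_+>A_-$ and $A_+>t(v)/2$. From $t(v)=A_++A_-$ we get
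\[
\big(e^{N(v)}-A_+\big)\Big(1-\frac1{A_+e^{N(v)}}\Big)=\frac{e^{2w(u)}-1}{A_+}.
\]
Since $\log A_+$ is the derivative of $N$ at $u$ in the direction $v$, it follows that
\[
2\int_C|\det(e,v)|\,d\mu(e)=N(v)-\log A_+\ll e^{-2N(u)-2N(v)}\le e^{-2R}.
\]
The same holds with $u$ and $v$ exchanged. On $C$ we have $|\det(e,u)|+|\det(e,v)|\gg1/R$. Hence the irrational directions have measure $O(R^3e^{-2R})$, and we let $R\to\infty$.
\end{proof}

\begin{example}
On the modular torus, take $x=(1,0)$. The sums of $|\det(r,x)|$ over the geodesics of traces $3,6,15,39$ are $2,4,12,16$. Exponentiating \eqref{eq:formula} gives
\[
\frac{3+\sqrt5}2=\frac95\Big(\frac{36}{32}\Big)^2\Big(\frac{225}{221}\Big)^6\Big(\frac{1521}{1517}\Big)^8\cdots .
\]
\end{example}

\section{Linear approximation on Farey cones}\label{sec:cones}

For the rest of the paper we fix $X_1$, $X_2$ and $\eps$, take $L$ large, and put
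\[
H=(\log L)^2 .
\]
Implied constants depend only on $X_1,X_2,\eps$. We write $L^{O(1)}$ for a positive quantity lying between two fixed powers of $L$. The letter $\eta$ stands for any quantity that is $O(e^{-cH})$ with some fixed $c>0$, so that $L^{O(1)}\eta=\eta$. A rational number has \emph{small height} if its numerator and denominator are bounded by a fixed power of $L$. Two different numbers of small height are at distance at least $L^{-O(1)}$.

In this section $N$ is either of the two norms. Since $O(n)$ lattice points have norm in $[n,n+1]$, for $Y\ge1$ we have
\begin{equation}\label{eq:tail}
\sum_{N(r)\ge Y}N(r)\,w(r)\ll Y^2e^{-2Y}.
\end{equation}

\begin{definition}[\emph{Base cones and admissible cones}]
The \emph{base cones} are the $O(H^2)$ cones of level $H$. An \emph{admissible cone} is a descendant of a base cone.
\end{definition}

\begin{lemma}\label{lem:linear}
For each base cone there is a linear form $\lambda$, with bounded coefficients, such that $\lambda\le N\le(1+\eta)\lambda$ on the closure of the cone.
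\end{lemma}

\begin{proof}
The terms of \eqref{eq:formula} with $\pm r$ outside the open cone are linear on its closure. Let $\lambda$ be their sum. The other terms have $N(r)>H$, and \eqref{eq:tail} applies to them.
\end{proof}

In particular, $N(x)=\lambda(x)+\eta$ for vectors in the closed cone whose length is bounded by a power of $L$. We use this constantly.

\begin{lemma}\label{lem:mult}
The closure of a base cone contains at most two primitive vectors of any given norm $y\le L$.
\end{lemma}

\begin{proof}
Suppose there are three. They are not collinear, because $N$ is strictly convex by \eqref{eq:formula}. So their differences include two independent integer vectors of length $O(L)$ on which $\lambda=\eta$. By Cramer's rule the coefficients of $\lambda$ are $\eta$, contradicting Lemma \ref{lem:linear}.
\end{proof}

\begin{definition}[\emph{Leaders}]
Let $J$ be an open sector contained in an admissible cone $B$. There is a unique descendant of $B$ which contains $J$ and has its mediant in $J$. This mediant is the \emph{leader} of $J$.
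\end{definition}

\begin{lemma}\label{lem:leader}
Suppose that $J\subset B$ contains a lattice vector of norm $O(L)$, and let $s$ be its leader. Then $N(s)=O(L)$, and:
\begin{enumerate}
\item every other primitive vector $r\in J$ has $N(r)\ge N(s)+h(B)-1$;
\item only $O(H^2)$ primitive vectors $r\in J$ have $N(r)\le N(s)+O(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cone uv\supset J$ be the cone with mediant $s$. A lattice vector in $J$ is $r=pu+qv$ with $p,q\ge1$, and
\[
N(r)\ge\lambda(r)=\lambda(s)+(p-1)\lambda(u)+(q-1)\lambda(v).
\]
Both $\lambda(u)$ and $\lambda(v)$ are at least $(1-\eta)h(B)\gg1$. All the assertions follow.
\end{proof}

\section{Coincidences in a plane}\label{sec:plane}

From now on, all coincidences are nontrivial and of size at most $L$. We regard them as vectors in $\Z^4$. This section is devoted to the following result.

\begin{prop}\label{prop:plane}
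Let $C_1,C_2$ be admissible cones for $X_1,X_2$. If a set $\mathcal S$ of coincidences in $C_1\times C_2$ spans a space of dimension at most $2$, then
\[
|\mathcal S|\ll L^{1+\eps}\Big(\frac1{h(C_1)}+\frac1{h(C_2)}\Big).
\]
\end{prop}

\subsection{Reduction to blocks}
We may assume $\mathcal S\neq\emptyset$, so that $h(C_i)\le L$. If one of the two projections of the span to $\R^2$ is not onto, then one of $v_1,v_2$ is the same for all pairs in $\mathcal S$, and Lemma \ref{lem:mult} gives $|\mathcal S|\le2$.

Otherwise the span is the graph of an invertible matrix $M=M_0/d$, where the integer $d$ and the entries of the integer matrix $M_0$ are $O(L^2)$. We use $M$ to identify the second plane with the first. This gives two lattices
\[
\Lambda_1=\Z^2,\qquad \Lambda_2=M^{-1}\Z^2
\]
in one plane. In this section we write $N_2$, $t_2$, $\lambda_2$ for the compositions with $M$, and we pull back the Farey cones of $X_2$. The elements of $\mathcal S$ become vectors that are primitive in both lattices and satisfy $N_1=N_2\le L$. We call them \emph{zeros}.

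\begin{definition}[\emph{Blocks}]
Let $C=\cone uv$ be admissible, with mediant $s$. The \emph{blocks} of $C$ are the cones $\cone{s+ju}{s+(j+1)u}$ and $\cone{s+jv}{s+(j+1)v}$, for $j\ge0$.
\end{definition}

The blocks are disjoint admissible cones with $h>H$. Together with the rays through their endpoints, they fill $C$. Since $\lambda(s+ju)\ge(j+1)\lambda(u)$, and similarly for $v$, only $O(L/h(C))$ of these endpoints have norm at most $L$, and
\begin{equation}\label{eq:blocks}
\sum_{B:\ h(B)\le L}\frac1{h(B)}\ll\frac{\log L}{h(C)} .
\end{equation}

\begin{lemma}\label{lem:block}
Let $B_1,B_2$ be blocks of $C_1,C_2$. The sector $I=B_1\cap B_2$ contains $O(L^{1+\eps}/h)$ zeros, where $h=\max(h(B_1),h(B_2))$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:plane}, assuming Lemma \ref{lem:block}]
There are $O(L/h(C_1)+L/h(C_2))$ zeros on the rays separating the blocks. A nonempty sector $B_1\cap B_2$ shares its counterclockwise boundary ray with $B_1$ or with $B_2$. Assign it to that block. No block receives more than one sector, and a block with $h>L$ contains no zero. Now sum the bound of Lemma \ref{lem:block} using \eqref{eq:blocks}, and rename $\eps$.
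\end{proof}

We turn to Lemma \ref{lem:block}. By symmetry we may assume $h=h(B_1)$. We may also assume that $I$ contains at least two zeros. Then the endpoints of $B_1$ and $B_2$ have norm $O(L)$, and $\lambda_1-\lambda_2$ takes the value $\eta$ at two independent integer vectors of length $O(L)$. Hence
\begin{equation}\label{eq:same}
\text{the coefficients of $\lambda_1-\lambda_2$ are $\eta$.}
\end{equation}

\subsection{The case of equal lattices}

\begin{lemma}\label{lem:equal}
Under these assumptions, $\Lambda_1\neq\Lambda_2$.
\end{lemma}

\begin{proof}
Suppose $\Lambda_1=\Lambda_2$, that is, $M\in GL_2(\Z)$. By \eqref{eq:same}, the closures of $B_1$ and $B_2$ lie, apart from the origin, in the half-plane $\lambda_1>0$. Edges of the Farey graph do not cross, so the two cones are nested and $I$ is one of them.

Let $\cone uv$ be a descendant of $I$ that contains a zero. For $i=1,2$, put $x=N_i(u)$ and $y=N_i(v)$. Then $x,y\ge H$ and $N_i(u+v)=x+y+\eta$. So $t_i(u+v)$ is the larger root of \eqref{eq:fricke}:
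\[
t_i(u+v)=2\cosh x\cosh y+2\sqrt{\sinh^2x\,\sinh^2y-\kappa}.
\]
The right side is strictly increasing in $x$ and in $y$.

Put $f=N_1-N_2$. If $f(u)=f(v)=0$, then also $f(u+v)=0$, so $t_1=t_2$. In this case $M$ is induced by an isometry, which is impossible since our coincidences are nontrivial. If $f(u),f(v)\ge0$ and they are not both $0$, then $f(u+v)>0$. Repeating this along the descendants which lead to the zero, we find that $f$ is positive at the zero, which is absurd. The same applies to $-f$. Thus $f(u)f(v)<0$ for every descendant that contains a zero.

Now take the smallest descendant containing two given zeros. Either its mediant is one of them and a child contains the other, or both children contain a zero. Each alternative contradicts the condition on signs.
\end{proof}

\subsection{Test functions}
Write $B_1=\cone{u_0}{v_0}$. We parametrize its rays by $(1-\xi)u_0+\xi v_0$, $0<\xi<1$, and order vectors according to $\xi$. Let $F_i(\xi)$ be the value of $N_i$ at this point, and put
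\[
F=F_1-F_2,\qquad \mu_i=F_i'',\qquad \nu=\mu_1-\mu_2 .
\]
By \eqref{eq:formula}, the measure $\mu_i$ is purely atomic. Its \emph{atoms} are the primitive vectors $r=pu_0+qv_0$ of $\Lambda_i$ with $p,q>0$, and the mass of $r$ is
\begin{equation}\label{eq:mass}
2(p+q)\,\delta_i\,W(N_i(r)),\qquad\text{where }\delta_1=1,\ \delta_2=|\det M| .
\end{equation}
By the \emph{norm} of this atom we mean $N_i(r)$. An atom of norm $O(L)$ has mass $L^{O(1)}e^{-2N_i(r)}$, and its position $\xi$ has small height. The positions of the zeros have small height too.

We say that an atom $r$ of norm $O(L)$ \emph{dominates} a set of atoms if all their norms exceed that of $r$ by at least $H-2$. By \eqref{eq:tail}, their total mass is then $\eta$ times the mass of $r$. By Lemma \ref{lem:leader}(1), on an interval between two zeros in $I$, the leader for $\Lambda_i$ dominates the other atoms of $\Lambda_i$.

A \emph{test function} is a continuous, compactly supported, piecewise linear function $\varphi$ with $|\varphi|\le1$, all of whose breakpoints are zeros in $I$. Since $F$ vanishes at the breakpoints, two integrations by parts give
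\begin{equation}\label{eq:test}
\int\varphi\,d\nu=0 .
\end{equation}
For zeros $z<z'<z''$, the \emph{hat} on $(z,z',z'')$ is the test function with these breakpoints and value $1$ at $z'$.

\subsection{Branch points}

\begin{definition}[\emph{Heavy cones and branch points}]
A descendant of $B_1$ is \emph{heavy} if it contains at least three of the zeros in $I$. If both of its children are heavy, its mediant is a \emph{branch point}.
\end{definition}

Given a branch point $s$, we choose zeros
\[
z_1<z_2<z_3<s<z_4<z_5<z_6
\]
in $I$ and in the cone with mediant $s$. We put $J=(z_1,z_6)$. The leader of $J$ for $\Lambda_1$ is $s$. The next two lemmas show that branch points are rare.

\begin{lemma}\label{lem:match}
The leader of $J$ for $\Lambda_2$ is $\rho s$ for some rational $\rho>0$, and
\begin{equation}\label{eq:rho}
2(\rho-1)N_1(s)=\log(\rho\,\delta_2)+\eta .
\end{equation}
Moreover $\rho=|d|/g$ for some positive divisor $g$ of $\det M_0$.
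\end{lemma}

\begin{proof}
Let $s'$ be the leader for $\Lambda_2$. The hat on $(z_1,z_3,z_6)$ is at least $L^{-O(1)}$ at both $s$ and $s'$. So \eqref{eq:test} and domination show that the ratio of their masses is $L^{O(1)}$.

Suppose that $s$ and $s'$ have different positions. Then there is a test function supported in $\overline J$ with $\varphi(s')=0$ and $|\varphi(s)|\ge L^{-O(1)}$. Indeed, if $s'>z_4$ we take the hat on $(z_1,z_3,z_4)$, and if $s'<z_3$ the hat on $(z_3,z_4,z_6)$. Otherwise we take the function with breakpoints $z_1,z_3,z_4,z_6$ which on $[z_3,z_4]$ has slope $1$ and vanishes at $s'$. In each case the contribution of $s$ to \eqref{eq:test} is larger than all the others together, a contradiction.

Thus $s'=\rho s$. A test function equal to $1$ on $[z_3,z_4]$ shows that the two masses agree up to a factor $1+\eta$. By \eqref{eq:mass} and \eqref{eq:W},
\[
e^{-2N_1(s)}=\rho\,\delta_2\,e^{-2N_2(\rho s)}(1+\eta).
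\]
By \eqref{eq:same} we have $N_2(\rho s)=\rho N_1(s)+\eta$, and \eqref{eq:rho} follows.

Finally, $\rho M_0s/d$ is primitive in $\Z^2$. So $\rho=|d|/g$, where $g$ is the greatest common divisor of the entries of $M_0s$. Since $s$ is primitive, $g$ divides $\det M_0$.
\end{proof}

When $\rho=1$, the atoms of the two lattices at $s$ may cancel, and we have to look at the atoms next to them. Let $P$ be the index of $\Lambda_1\cap\Lambda_2$ in $\Lambda_1$.

\begin{lemma}\label{lem:common}
If $\rho=1$, then $N_1(s)\le2PH$.
\end{lemma}

\begin{proof}
By \eqref{eq:rho} we have $\delta_2=1+\eta$. Since $\delta_2$ has small height, $\delta_2=1$. Let $\cone{u_i}{v_i}\supset J$ be the descendant of $B_i$ with mediant $s$, labeled so that $u_i$ is on the side of $z_1$. The lattices have the same covolume, so $u_2=u_1+\tau s$ and $v_2=v_1-\tau s$ for some rational $\tau$. The denominator of $\tau$ is $P$, and $P\ge2$ by Lemma \ref{lem:equal}.

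Call the vectors $u_i+js$, for $i=1,2$ and $j\ge0$, the \emph{left neighbors} of $s$. They are distinct, they lie on one line parallel to $s$, and any two differ by a multiple of $s/P$. Suppose that $N_1(s)>2PH$, and let $r_-$ be the first left neighbor in the interval $(z_1,s)$. Its norm is $O(L)$, because $z_1$ and $s$ have norm $O(L)$.

We claim that $r_-$ dominates all other atoms in $(z_1,s)$, of both lattices. By Lemma \ref{lem:linear} and \eqref{eq:same}, we can compare norms using $\lambda_1$. The other left neighbors in the interval exceed $r_-$ in norm by at least $N_1(s)/P-1>H$. Any remaining atom of $\Lambda_i$ lies in a cone $\cone{u_i+js}{u_i+(j+1)s}$ whose second endpoint is in $(z_1,s)$. Its norm is, up to $\eta$, at least the sum of the norms of the endpoints, and the first endpoint has norm at least $H$. This proves the claim.

If $r_-$ were in $(z_1,z_3)$, the hat on $(z_1,z_2,z_3)$ would violate \eqref{eq:test}. Hence $r_-\in[z_3,s)$. In the same way there is an atom $r_+\in(s,z_4]$ which dominates all other atoms in $(s,z_6)$. Let $m$ be the larger of the masses of $r_-$ and $r_+$.

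Next we bound the net mass $\nu(s)$ at $s$. By \eqref{eq:mass} and \eqref{eq:W}, and since $N_i(s)\ge H$,
\[
|\nu(s)|\le\eta\,|N_1(s)-N_2(s)| .
\]
The function $F$ vanishes at $z_3$ and $z_4$, so between them $|F|\le|\nu|(J)$. Therefore
\[
|N_1(s)-N_2(s)|\le L^{O(1)}|\nu|(J)\le L^{O(1)}\big(|\nu(s)|+3m\big).
\]
These two inequalities give $|\nu(s)|\le\eta m$.

Now take the test function with breakpoints $z_1,z_2,z_5,z_6$ which on $[z_2,z_5]$ has slope $1$ and vanishes at the lighter of $r_-,r_+$. The heavier one contributes at least $L^{-O(1)}m$ to \eqref{eq:test} in absolute value, and everything else contributes $\eta m$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:block}]
Apart from at most two, each zero in $I$ is the mediant of a heavy cone or lies in a nonheavy child of a heavy cone. So it suffices to bound the number of heavy cones.

The heavy cones form a finite rooted tree, and their mediants have norm at most $L+1$. We divide this tree into descending paths. At a branch point $s=u+v$ with $N_1(u)\le N_1(v)$, we continue the current path into $\cone us$ and begin a new path at $\cone sv$. Along a path that begins at a cone $C$, the value of $\lambda_1$ at the mediant grows by at least $h(C)/2$ at each step. For the new path we have $h(\cone sv)\ge N_1(s)/2$. Hence the number of heavy cones is
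\[
\ll\frac Lh+L\sum_{s}\frac1{N_1(s)},
\]
where $s$ runs over the branch points. We write $s=pu_0+qv_0$ and group the branch points according to $\rho$.

Fix $\rho\ne1$. Since $\rho$ has small height, \eqref{eq:rho} confines $N_1(s)$ to an interval $[y,y+1]$, with $y\ge h$. There are $O(y/h)$ possible values of $p$, and each allows at most one value of $q$. So these branch points contribute $O(1/h)$ to the sum. The number of possible $\rho$ is at most the number of divisors of $\det M_0$, which is $O(L^\eps)$.

The branch points with $\rho=1$ lie in $\Lambda_1\cap\Lambda_2$ and are pairwise nonparallel. Consider those with $p+q\le R$, in their natural order. Consecutive ones span, with the origin, nonoverlapping triangles of area at least $P/2$ inside a triangle of area $R^2/2$. So there are at most $1+R^2/P$ of them. We have $N_1(s)\ge(p+q)h/2$, and Lemma \ref{lem:common} together with $h>H$ gives $p+q\le4P$. These branch points therefore contribute
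\[
\ll\frac1h\sum_{R=2^j\le8P}\frac{1+R^2/P}{R}\ll\frac1h .
\]
Altogether there are $O(L^{1+\eps}/h)$ heavy cones.
\end{proof}

\section{Coincidences in a hyperplane and proof of the main theorem}\label{sec:hyperplane}

\begin{prop}\label{prop:hyper}
For base cones $C_1,C_2$ of $X_1,X_2$, the number of coincidences in $C_1\times C_2$ is $O(L^{1+\eps}H^4\log L)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:hyper}]
There are $O(H^4)$ pairs of base cones. By Lemma \ref{lem:mult}, there are $O(H^4)$ coincidences in which $v_1$ or $v_2$ is an endpoint of a base cone. The total is $O(L^{1+\eps}H^8\log L)=O(L^{1+2\eps})$, and $\eps$ is arbitrary.
\end{proof}

\subsection{The first linear relation}
The form $\lambda_1(v_1)-\lambda_2(v_2)$ takes the value $\eta$ at every coincidence in $C_1\times C_2$. Its coefficients are not all $\eta$, so by Cramer's rule these coincidences do not span $\R^4$. If they span a space of dimension at most $2$, then Proposition \ref{prop:plane} applies. We therefore assume that they span a hyperplane
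\[
a_1(v_1)=a_2(v_2).
\]
Here $a_1,a_2$ are linear forms with integer coefficients of size $O(L^3)$, namely the minors of three independent coincidences.

Complete these three vectors to a basis of $\R^4$ by a standard basis vector, and apply Cramer's rule again. We find a real $\theta$ such that the coefficients of $\lambda_1-\theta a_1$ and $\lambda_2-\theta a_2$ are $\eta$. So, after a simultaneous change of sign, $a_i$ is positive at both endpoints of $C_i$ for $i=1,2$.

Writing $C_i=\cone uv$, parametrize its rays by the segment $a_i=1$, and put
\[
G_i(\xi)=N_i\Big((1-\xi)\frac{u}{a_i(u)}+\xi\frac v{a_i(v)}\Big),\qquad 0<\xi<1 .
\]
This function is convex. By \eqref{eq:formula}, its right derivative $G_i'$ increases only by jumps, and the jump at a primitive vector $r$ is $2w(r)a_i(r)/(a_i(u)a_i(v))$. A coincidence gives a point $(\xi_1,\xi_2)$, with coordinates of small height, such that
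\begin{equation}\label{eq:G}
G_1(\xi_1)=G_2(\xi_2).
\end{equation}
A set of coincidences spans a space of dimension at most $2$ if the corresponding points are collinear.

\subsection{Steep cones}
We now subdivide each base cone so that $G_i$ is nearly affine on the pieces, in comparison with its own slope. We drop the index $i$. For real $y$, let
\[
E_y=\{\xi:|G'(\xi)|\le e^{-2y}\},
\]
which is an interval by convexity. The jump at $r$ is at least $L^{-O(1)}e^{-2N(r)}$. So every primitive vector in the interior of $E_y$ has norm at least $y-H$. By Lemma \ref{lem:leader}(2), for $y=O(L)$,
\begin{equation}\label{eq:window}
\overline{E_y}\text{ contains $O(H^2)$ primitive vectors of norm at most }y+O(H).
\end{equation}

\begin{definition}[\emph{Steep cones}]
Let $D$ be a descendant of the base cone whose mediant $s$ has norm $O(L)$. Put $m(D)=\inf_D|G'|$. We say that $D$ is \emph{steep} if $m(D)\ge e^{H-2N(s)}$. In this case we define $y(D)$ by $m(D)=e^{-2y(D)}$.
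\end{definition}

By Lemma \ref{lem:leader} and \eqref{eq:tail}, the oscillation of $G'$ on $D$ is at most $L^{O(1)}e^{-2N(s)}$. This has two consequences.
\begin{itemize}
\item If $D$ is steep, then $G'=\pm m(D)(1+\eta)$ on $D$, with constant sign. In particular $D\subset E_{y(D)-1}$.
\item If $D$ is not steep, then $D\subset E_{N(s)-H}$.
\end{itemize}

Start with the base cone. Whenever a cone is not steep and its mediant has norm at most $L+1$, replace it by its children, and call the mediant a \emph{cut vector}. This process terminates. Let $\mathcal D$ be the set of steep cones at the end. Every primitive vector of norm at most $L$ in the base cone is a cut vector or lies in a member of $\mathcal D$.

\begin{lemma}\label{lem:steep}
The subdivision has the following properties.
\begin{enumerate}
\item There are $O(LH^2)$ cut vectors and $O(LH^2)$ members of $\mathcal D$.
\item $\sum_{D\in\mathcal D}1/h(D)\ll H^2\log L$.
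\item For $y=O(L)$, only $O(H^2)$ members of $\mathcal D$ have $|y(D)-y|\le H$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cut vector with norm in $[n,n+1]$ lies in $E_{n-H}$. By \eqref{eq:window} there are $O(H^2)$ of these for each $n$. Each endpoint of a member of $\mathcal D$ is a cut vector or an endpoint of the base cone, and belongs to at most two members. This gives (1) and (2).

For (3), suppose that $|y(D)-y|\le H$ and that $D$ is not the base cone. The mediant $s$ of its parent is an endpoint of $D$. Since $D\subset E_{y-H-1}$, the vector $s$ lies in the closure of this interval. The parent is not steep, so $D\subset E_{N(s)-H}$, which gives $N(s)\le y(D)+H\le y+2H$. By \eqref{eq:window} there are $O(H^2)$ possibilities for $s$.
\end{proof}

\subsection{The final count}

\begin{proof}[Proof of Proposition \ref{prop:hyper}]
Construct $\mathcal D_1$ and $\mathcal D_2$ as above. By Lemmas \ref{lem:steep}(1) and \ref{lem:mult}, there are $O(LH^2)$ coincidences in which $v_1$ or $v_2$ is a cut vector. Each of the others lies in a product $D_1\times D_2$ with $D_i\in\mathcal D_i$.

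First consider those with $y(D_2)>y(D_1)+H$, and fix $D_1$. All the cones $D_2$ in question lie in the interval $E_{y(D_1)+H-1}$ for $G_2$. On this interval $G_2$ varies by $\eta\,m(D_1)$. On the other hand, the values of $G_1$ at two different primitive vectors of norm at most $L$ in $D_1$ differ by at least $L^{-O(1)}m(D_1)$. By \eqref{eq:G}, only one $v_1\in D_1$ can occur, and it has at most two partners $v_2$. So there are $O(LH^2)$ such coincidences in all. The case $y(D_1)>y(D_2)+H$ is symmetric.

Now fix $D_1,D_2$ with $|y(D_1)-y(D_2)|\le H$, and let $m=\max(m(D_1),m(D_2))$. Subtracting the equations \eqref{eq:G} for two coincidences in $D_1\times D_2$, we get
\[
\pm m(D_1)(\xi_1-\xi_1')\pm m(D_2)(\xi_2-\xi_2')=\eta\,m,
\]
where the signs depend only on $D_1$ and $D_2$. If three of the points $(\xi_1,\xi_2)$ were not collinear, their differences would have determinant at least $L^{-O(1)}$ in absolute value. This would force $m\le\eta m$, which is impossible. Hence the coincidences in $D_1\times D_2$ span a space of dimension at most $2$, and Proposition \ref{prop:plane} applies to them.

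By Lemma \ref{lem:steep}(3), each cone belongs to $O(H^2)$ of these pairs. By Lemma \ref{lem:steep}(2), the remaining coincidences therefore number
\[
\ll L^{1+\eps}H^2\Big(\sum_{D_1\in\mathcal D_1}\frac1{h(D_1)}+\sum_{D_2\in\mathcal D_2}\frac1{h(D_2)}\Big)\ll L^{1+\eps}H^4\log L .
\]
This proves Proposition \ref{prop:hyper}, and with it Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{LLRS}

\bibitem[Aig]{Aig} M. Aigner, \emph{Markov's theorem and 100 years of the uniqueness conjecture}, Springer, 2013.

\bibitem[Bar]{Bar} A. Baragar, On the unicity conjecture for Markoff numbers, \emph{Canad. Math. Bull.} 39 (1996).

\bibitem[BP]{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989).

\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, Markoff triples and strong approximation, \emph{C. R. Math. Acad. Sci. Paris} 354 (2016).

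\bibitem[But]{But} J. O. Button, Markoff numbers, principal ideals and continued fraction expansions, \emph{J. Number Theory} 87 (2001).

\bibitem[Coh]{Cohn} H. Cohn, Approach to Markoff's minimal forms through modular functions, \emph{Ann. of Math.} 61 (1955).

\bibitem[DLN]{DLN} N. M. Doan, X. Li and V. Nguyen, McShane--Rivin norm balls and simple-length multiplicities, preprint, 2026.

\bibitem[FST]{FST} S. Fomin, M. Shapiro and D. Thurston, Cluster algebras and triangulated surfaces. Part I: Cluster complexes, \emph{Acta Math.} 201 (2008).

\bibitem[Fro]{Fro} G. Frobenius, \"Uber die Markoffschen Zahlen, \emph{Sitzungsber. K\"onigl. Preuss. Akad. Wiss. Berlin} (1913).

\bibitem[Gas]{Gas} J. Gaster, Boundary slopes for the Markov ordering on relatively prime pairs, \emph{Adv. Math.} 403 (2022).

\bibitem[Gol]{Gol} W. M. Goldman, Trace coordinates on Fricke spaces of some simple hyperbolic surfaces, in \emph{Handbook of Teichm\"uller theory, Vol. II}, Eur. Math. Soc., 2009.

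\bibitem[Hin]{Hin} R. Hines, An infinite product on the Teichm\"uller space of the once-punctured torus, preprint, 2020.

\bibitem[LLRS]{LLRS} K. Lee, L. Li, M. Rabideau and R. Schiffler, On the ordering of the Markov numbers, \emph{Adv. in Appl. Math.} 143 (2023).

\bibitem[McS]{McS} G. McShane, Convexity and Aigner's conjectures, preprint, 2021.

\bibitem[MP]{MP} G. McShane and H. Parlier, Multiplicities of simple closed geodesics and hypersurfaces in Teichm\"uller space, \emph{Geom. Topol.} 12 (2008).

\bibitem[MR]{MR} G. McShane and I. Rivin, A norm on homology of surfaces and counting simple geodesics, \emph{Int. Math. Res. Not.} (1995).

\bibitem[MSW]{MSW} G. Musiker, R. Schiffler and L. Williams, Positivity for cluster algebras from surfaces, \emph{Adv. Math.} 227 (2011).

\bibitem[MW]{MW} G. Musiker and L. Williams, Matrix formulae and skein relations for cluster algebras from surfaces, \emph{Int. Math. Res. Not.} (2013).

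\bibitem[Pro]{Pro} J. Propp, The combinatorics of frieze patterns and Markoff numbers, \emph{Integers} 20 (2020).

\bibitem[RS]{RS} M. Rabideau and R. Schiffler, Continued fractions and orderings on the Markov numbers, \emph{Adv. Math.} 370 (2020).

\bibitem[Sch1]{Sch1} P. Schmutz, Systoles of arithmetic surfaces and the Markoff spectrum, \emph{Math. Ann.} 305 (1996).

\bibitem[Sch2]{Sch2} P. Schmutz Schaller, Geometry of Riemann surfaces based on closed geodesics, \emph{Bull. Amer. Math. Soc.} 35 (1998).

\bibitem[Zag]{Zag} D. Zagier, On the number of Markoff numbers below a given bound, \emph{Math. Comp.} 39 (1982).

\end{thebibliography}

\end{document}
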